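# KPZ universality without integrability for zero-range and chipping models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that totally asymmetric zero-range processes with concave jump rates such as $g(n)=\sqrt n$ converge to the KPZ fixed point and to the directed landscape. The rates need only satisfy a mild quantitative form of strict concavity. The same holds for a class of chipping models with factorized steady state that contains Povolotsky's $q$-Hahn family. The rates are fixed and need not be close to those of a solvable model. The proof compares any two models of the class directly, and exact solvability is used only to identify the common limit.

## 1. Introduction

Povolotsky [P2] determined which chipping models with factorized steady state [EMZ] are solvable by the coordinate Bethe ansatz. The main reason to look for such models is the belief that the non-solvable ones have the same large-scale fluctuations. We prove this for an infinite-dimensional class of models.

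### 1.1 The models

Particles on $\mathbb Z$ jump one step to the right. A height function $\mathsf h$ encodes the occupation numbers by $\eta_i=\mathsf h(i-1)-\mathsf h(i)$, and $\mathsf h(i)$ increases by one whenever a particle leaves $i$. Fix $c_*\in(0,1)$ and $p\ge0$, and put $q_n=1-c_*n^{-p}$.

**(Z) Zero-range processes.** In continuous time, a site with $n$ particles emits one at rate $g(n)$, where $g(0)=0<g(1)$. With $d_n=g(n)-g(n-1)$, we assume
$$0\le d_{n+1}\le q_nd_n\qquad(n\ge1).$$
Examples are $n^a$ for $0<a<1$, $\log(1+n)$, $n/(n+1)$ and $\mathbf 1_{n\ge1}$. The coordinate Bethe ansatz requires $g(n)\propto1-q^n$ [P1]. Put $f(n)=1/(g(1)\cdots g(n))$ and $\Lambda(\theta)=e^\theta$.

**(C) Chipping models.** In discrete time, and independently at all sites, $m$ out of $n$ particles jump with probability
$$\varphi(m|n)=v(m)w(n-m)/f(n),\qquad f=v*w.$$
Here $v\ge0$, $v(0)v(1)>0$, $w>0$, and $f$ grows at most exponentially. We assume that there is a random sequence $\zeta\in\{0,1\}^{\mathbb N}$ such that $m(n)=\zeta_1+\dots+\zeta_n$ has law $\varphi(\cdot|n)$ and
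$$P(\zeta\text{ begins with }u01u')\le q_n\,P(\zeta\text{ begins with }u10u')\tag{1}$$
for all words $u$ of length $n-1$ and all words $u'$. Put $\Lambda(\theta)=\log\sum_mv(m)e^{\theta m}$.

Class (C) contains the following models.

- The parallel-update zero-range process with hopping probability $g(n)<1$, for any $g$ as in (Z). Here $\zeta$ has at most one 1, which is at position $n$ with probability $d_n$.
- The $q$-Hahn models of [P2] with $0\le q<1$ and $0\le\nu<\mu<1$. Given the past and $m(n)=m$, let $\zeta_{n+1}=1$ with probability $q^{n-m}(\mu-\nu q^m)/(1-\nu q^n)$. The $q$-Pascal rule gives the $q$-Hahn law, and the two probabilities in (1) have ratio $q$.

Let $A(\theta)=\log\sum_nf(n)e^{\theta n}$ and $\theta_c=\sup\{\theta:A(\theta)<\infty\}$. For $\theta<\theta_c$, the product measure $\nu_\theta$ with marginal $f(n)e^{\theta n-A(\theta)}$ is invariant. It has density $\rho=A'(\theta)$, variance $\chi=A''(\theta)$ and flux $H(\rho)=\Lambda'(\theta)$.

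We always have $H''<0$. Indeed, $H=E\bar g(\eta_0)$, where $\bar g(n)$ is $g(n)$ or $Em(n)$, and $\bar g$ is concave and not affine. Differentiation gives $H''=\chi^{-2}E[\bar g(\eta_0)P_2(\eta_0)]$, where $P_2$ is the monic orthogonal quadratic. Subtracting from $\bar g$ its chord over the two roots of $P_2$ makes the integrand nonpositive and not identically zero.

### 1.2 The result

Fix $\theta<\theta_+<\theta_c$, and evaluate $\rho,\chi,H,H',H''$ at $\theta$. Interpolate heights linearly in space and set
$$h^N_t(x)=\frac{Hs-\rho i-\mathsf h_s(i)}{\sqrt\chi\,N},\qquad s=\frac{2N^3t}{|H''|\sqrt\chi},\qquad i=H's+2N^2x.\tag{2}$$

Run all initial conditions with the same noise (see §2), together with a stationary process $\omega$ of law $\nu_{\theta_+}$. Consider the process that at rescaled time $t$ has rescaled height $0$ at $x$, agrees with $\omega$ up to $x$, and is empty to the right of $x$. Write $\Gamma_{t,t'}(x,y)$ for its rescaled height at time $t'$ and position $y$, and put $\Gamma_t=\Gamma_{0,t}$.

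Let $\mathfrak h$ denote the KPZ fixed point [MQR] and $\mathcal L$ the directed landscape [DOV].

**Theorem.** *For every model in (Z) or (C), the following hold as $N\to\infty$.*

*(a) Suppose that the initial data are independent of the noise, that $h^N_0\to\mathfrak h_0$ in law locally uniformly, and that $\sup_x|h^N_0(x)|/(1+|x|)$ is tight. Then for all $0<t_1<\dots<t_k$,*
$$(h^N_{t_1},\dots,h^N_{t_k})\to(\mathfrak h_{t_1},\dots,\mathfrak h_{t_k})$$
*in law, locally uniformly in space.*

*(b) Start from $\nu_{\theta_+}$ on the sites $i\le0$, no particles on the sites $i>0$, and $\mathsf h_0(0)=0$. Then the same convergence holds, with $\mathfrak h$ started from the narrow wedge.*

*(c) $\Gamma_{t,t'}(x,y)\to\mathcal L(x,t;y,t')$ in law, jointly over all rational $x,y$ and $t<t'$.*

In particular, the fluctuations along a characteristic have size $(\chi^2|H''|s/2)^{1/3}$. Their limit law is GUE Tracy–Widom for step data, GOE Tracy–Widom (up to the usual factor) for flat data, and Baik–Rains for stationary data.

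### 1.3 Previous work

Convergence to the KPZ fixed point is known for solvable models, including TASEP [MQR], the KPZ equation [QS, Vi], and ASEP and the stochastic six-vertex model [ACH]. For the solvable members of our class, one-point limits were obtained from exact formulas in [FV, Ve, IMS].

Outside solvable models, the known limit theorems involve a small parameter. Examples are weak asymmetry [GJS] and the perturbations of TASEP treated by Quastel and Sarkar [QS] (see [DZ] for the precise statement).

For non-solvable zero-range processes with fixed rates, the best previous result is that of Balázs, Komjáthy and Seppäläinen [BKS]. They showed that the stationary current variance has order $s^{2/3}$ in the case $p=0$ of (Z). Landon, Noack and Sosoe [LNS] proved an analogue for interacting diffusions. To our knowledge, no KPZ limit law was previously known for any non-solvable model in (Z) or (C).

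### 1.4 Method

Up to logarithmic errors, the dynamics is max-plus linear and its time reversal is min-plus linear. We replace one model by another in time strips of width $\delta$, and within each strip one spatial window of length $r=\delta^{0.55}$ at a time.

A time-reversal identity cancels all first-order errors. A second-order error has size about $r$. It occurs only if the window contains both the minimizer of the backward problem and the maximizer of the forward problem, and these two events are negatively correlated. The error per strip is therefore about $r^2=\delta^{1.1}$, which is $o(\delta)$.

Several ingredients have precedents. The time reversal is the symmetry of the Markov matrix used in [P2]. Lemma 1 with $F=1$ is an identity of Rains and Emrah–Janjigian–Seppäläinen type [R, EJS], and Lemma 4 follows their method. Lemma 2 combines the microscopic concavity of [BKS] with Gärtner's exponential transform [G]. Forward–backward comparison appears in [QS], and a Lindeberg exchange of time strips appears in [DZ]. The main new step is §4.

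We quote three facts about the limit objects.

- **(F1)** [MQR, Theorem 3.13]. Rescale the TASEP height as $\epsilon^{1/2}[h_{2\epsilon^{-3/2}t}(2\epsilon^{-1}x)+\epsilon^{-3/2}t]$. If it converges at time $0$ in their space UC of upper semicontinuous functions with a linear upper bound, then at later times it converges in law to the KPZ fixed point.
- **(F2)** [NQR, DOV]. We may take $\mathfrak h_t(y)=\sup_x(\mathfrak h_0(x)+\mathcal L(x,0;y,t))$. The field $\mathcal L$ is continuous and reflection invariant in law, and $\mathcal L(x,0;y,t)\sim-x^2/t$ as $|x|\to\infty$, locally uniformly in $y$. Hence $\mathfrak h_t$ is continuous in $\mathfrak h_0$ under locally uniform convergence with a common linear upper bound.
- **(F3)** [DZ, Theorem 1.1]. Let $\mathcal M(x,t;y,t')$ be a random function of rational arguments with $t<t'$. Suppose that it satisfies $\mathcal M(o;o')+\mathcal M(o';o'')\le\mathcal M(o;o'')$, has independent time increments, and that each $\mathcal M(o;\cdot)$ has the finite-dimensional laws of $\mathcal L(o;\cdot)$. Then $\mathcal M$ has the law of $\mathcal L$.

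## 2. Two microscopic facts

Constants may depend on the model, on $\theta$ and $\theta_+$, and on a bound $T$ for rescaled times. "W.o.p." means with probability $1-O(N^{-\infty})$, that is, with failure probability smaller than every power of $N$. We suppress integer parts, which move microscopic arguments by $O(1)$.

**Coupling.** In (C), attach an independent copy of $\zeta$ to each site and time. In (Z), each site receives marks $k\ge1$ at rate $d_k$, and at a mark $k$ we put $m(n)=\mathbf 1_{n\ge k}$. In both cases an update is
$$\mathsf h(i)\mapsto\mathsf h(i)+m(\mathsf h(i-1)-\mathsf h(i)).$$
Both $m(n)$ and $n-m(n)$ are nondecreasing. Hence the evolution preserves the order of heights and the order of configurations. It also commutes with adding constants.

Information travels only to the right. A discrepancy makes at most one jump per step in (C), and jumps at rate at most $g(1)$ in (Z). So for polynomially bounded configurations, deleting the particles outside $I_N=[-N^4,N^4]$ w.o.p. does not change $\mathsf h_s(i)$ for $|i|\le N^4/2$ and $s\le CN^3$.

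### 2.1 Time reversal

Pairs of profiles are taken modulo a common additive constant. Put $\mathsf h^*(i)=-\mathsf h(-i)$.

Let $P^{\theta_1,\theta_2}_i$ be the law of $(\mathsf h_0,\mathsf h_s)$ for product initial data with parameter $\theta_1$ at sites $\le i$ and $\theta_2$ at sites $>i$. Let $\bar P^{\theta_1,\theta_2}_i$ be the law of $(\mathsf h_s^*,\mathsf h_0^*)$ under $P^{\theta_2,\theta_1}_{-i}$. Thus under $\bar P$ the *final* profile has the product law and is evolved backward.

**Lemma 1.** *For every bounded function $F$ of finitely many height differences,*
$$E^{\theta_1,\theta_2}_i\big[Fe^{(\theta_2-\theta_1)(\mathsf h_s(j)-\mathsf h_0(i))}\big]=e^{s[\Lambda(\theta_2)-\Lambda(\theta_1)]-(j-i)[A(\theta_2)-A(\theta_1)]}\,\bar E^{\theta_1,\theta_2}_j[F].$$

*Proof.* The stationary process has two properties.

1. Its time reversal, including the currents, is its mirror image.
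2. The flow across a bond is Poisson of rate $e^\theta$ in (Z), and i.i.d. with law proportional to $v(m)e^{\theta m}$ in (C).

For (Z) these are the standard reversal and Burke theorems [K]. In (C), the numbers of jumping and staying particles at all sites are independent under $\nu_\theta$, with laws proportional to $v(k)e^{\theta k}$ and $w(k)e^{\theta k}$. Group the stayers at $i$ with the jumpers from $i-1$. This shows that $\nu_\theta$ is invariant and that, given the new configuration, the arrivals are independent with laws $\varphi(\cdot|\eta_i)$. That is property 1. The number of jumpers from $i$ is also independent of the new configuration on sites $\le i$, and hence of all later flow out of $i$. That is property 2.

Take $k$ to the right of all sites involved, and put $\Delta A=A(\theta_2)-A(\theta_1)$. Sites $>k$ have no influence. Changing measure on $(i,k]$ turns the left side into
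$$e^{-(k-i)\Delta A}\,E_{\nu_{\theta_1}}\big[F\,e^{(\theta_2-\theta_1)(\mathsf h_s(j)-\mathsf h_s(k))}\,e^{(\theta_2-\theta_1)(\mathsf h_s(k)-\mathsf h_0(k))}\big].$$
Now view the process backward. The sites $\le k$ evolve from their time-$s$ configuration, their own noise, and the flow entering from $k+1$. These three inputs are independent.

The first exponential changes the parameter on $(j,k]$ to $\theta_2$, with normalization $e^{(k-j)\Delta A}$. The second changes the entering flow into the one produced by $\nu_{\theta_2}$, with normalization $e^{s[\Lambda(\theta_2)-\Lambda(\theta_1)]}$. ∎

In rescaled units, *tilt* $\beta$ means parameter $\theta+\beta/(\sqrt\chi N)$. The corresponding profile converges to Brownian motion with variance $2$ and drift $2\beta$.

After centering as in (2), the exponent in Lemma 1 is the integral of $s(H(\rho(\vartheta))-H)-(j-i)(\rho(\vartheta)-\rho)$ over $\vartheta\in[\theta_1,\theta_2]$. For bounded tilts $\alpha,\beta$, Taylor expansion gives
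$$E^{\alpha,\beta}_x\big[Fe^{(\alpha-\beta)(h_t(y)-h_0(x))}\big]=e^{\frac t3(\alpha^3-\beta^3)+(y-x)(\alpha^2-\beta^2)+O\left(\frac{1+|y-x|}N\right)}\,\bar E^{\alpha,\beta}_y[F].\tag{3}$$

### 2.2 The dynamics nearly commutes with minima

**Lemma 2.** *Let $(\mathsf h^1,\mathsf h^2,\omega_0)$ be independent of the subsequent noise, with $\eta^1\le\eta^2\le\omega_0$. Let $\mathsf h^3=\mathsf h^1\wedge\mathsf h^2$ initially. For each $s\le CN^3$, w.o.p.,*
$$0\le\mathsf h^1_s\wedge\mathsf h^2_s-\mathsf h^3_s\le(\log N)^{2p+2}\quad\text{on }[-N^4/2,N^4/2].$$

*Proof.* Restrict to $I_N$. The first inequality is monotonicity. We have $\eta^1\le\eta^3\le\eta^2$ at all times. Since $\omega$ is stationary with exponential tails, w.o.p. $\eta^2\le n_*:=\lceil\log^2N\rceil$ throughout $I_N\times[0,s]$. Put $q=q_{n_*}$.

Consider one update and integers $n_1<n<n_2\le n_*$. Conditionally on $m(n_1),m(n_2),m(n-1),m(n+1)$, we claim that
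$$E\,q^{m(n)}\le\frac{q\cdot q^{m(n-1)}+q^{m(n+1)}}{1+q}.$$
If $m(n+1)-m(n-1)$ is $0$ or $2$, this is an equality. If it is $1$, our hypothesis says that $m(n)=m(n+1)$ with probability at least $1/(1+q)$, which proves the claim.

Since $q^n=(q\cdot q^{n-1}+q^{n+1})/(1+q)$, the quantity $E[q^{m(n)}\mid m(n_1),m(n_2)]$ is a convex function of $q^n$. It therefore lies below its chord:
$$E[q^{m(n)}\mid m(n_1),m(n_2)]\le a_0+a_1q^n,\qquad n_1\le n\le n_2,\tag{4}$$
with equality at both ends. Here $a_1\ge0$ because $m(n)$ is nondecreasing, and $a_0\ge0$ because $n-m(n)$ is nondecreasing. If $n_1=n_2$, take $a_1=0$.

Condition on the trajectories $\mathcal E$ of $\mathsf h^1$ and $\mathsf h^2$, and work on the event $\eta^2\le n_*$. The updates remain independent. Each is conditioned only on $m(n_1)$ and $m(n_2)$, where $n_1=\eta^1_i$ and $n_2=\eta^2_i$.

Multiplying (4) by $q^{\mathsf h(i)}$ shows that an update replaces $q^{\mathsf h(i)}$ by
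$$a_0q^{\mathsf h(i)}+a_1q^{\mathsf h(i-1)}$$
for $\mathsf h=\mathsf h^1,\mathsf h^2$, and by at most this in conditional mean for $\mathsf h=\mathsf h^3$. The coefficients are nonnegative and $\mathcal E$-measurable. By induction,
$$E\big[q^{\mathsf h^3_s(i)}\mid\mathcal E\big]\le q^{\mathsf h^1_s(i)}+q^{\mathsf h^2_s(i)}.$$
The difference in the lemma thus exceeds $K$ at a given site with conditional probability at most $2q^K$. Take $K=(\log N)^{2p+2}$ and use a union bound. ∎

## 3. Variational formula and locality

Write $\Phi_t$ for the random evolution of rescaled profiles. Because of the sign in (2), microscopic minima become maxima.

Call a profile *regular* if
$$\mathsf h(j)-\mathsf h(i)\le\sum_{j<k\le i}\omega_k+\log^2N\qquad\text{for all }j\le i\text{ in }I_N.$$
Profiles with $\eta\le\omega$ are regular. By Chernoff's bound, product data with parameters $\theta+o(1)$ are regular w.o.p., and so is the discretization of a fixed Lipschitz rescaled profile.

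**Lemma 3.** *Let $(h,\omega_0)$ be independent of the subsequent noise, with $h$ regular w.o.p. For each $t\le T$, w.o.p.,*
$$\Big|\Phi_th(y)-\max_x\big(h(x)+\Gamma_t(x,y)\big)\Big|\le\varepsilon_N:=\frac{(\log N)^{2p+4}}N\qquad\text{for all }|y|\le N.$$
*Here and below, $x$ ranges over the rescaled sites of $I_N$.*

*Proof.* Let $\mathsf e_i$ have configuration $\omega\mathbf 1_{\le i}$ and satisfy $\mathsf e_i(i)=0$. For an interval $I$, put $\mathsf h_I=\min_{i\in I}(\mathsf h(i)+\mathsf e_i)$. Regularity gives $\mathsf h-\log^2N\le\mathsf h_{I_N}\le\mathsf h$ on $I_N$.

The configuration of $\mathsf h_I$ lies between $0$ and $\omega$. It equals $\omega$ at sites $\le\min I$ and vanishes at sites $>\max I$. So for adjacent intervals $I<I'$, the configurations of $\mathsf h_I$ and $\mathsf h_{I'}$ are ordered, and Lemma 2 applies.

Bisect $I_N$ repeatedly down to single sites. This uses Lemma 2 polynomially many times, and the errors add only over the $O(\log N)$ levels. ∎

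A profile with $\eta\le\omega$ satisfies $\mathsf h\le\mathsf h(i)+\mathsf e_i$ for every $i$. By monotonicity,
$$\Gamma_{t,t''}(x,z)\ge\Gamma_{t,t'}(x,y)+\Gamma_{t',t''}(y,z).\tag{5}$$

**Lemma 4.** *Locally uniformly in $\theta$, the stationary process satisfies*
$$P(|h_1(0)-h_0(0)|>u)\le Ce^{-cu}+O(N^{-\infty}).$$

*Proof.* Let $1\le R\le N$. Couple monotonically the product data that have tilts $\alpha,\beta$ on the two sides of $R$ and height $0$ at $R$. Let $G(\alpha,\beta)$ be the resulting value of $h_1(0)$. Then $G(0,-1)\le G(0,0)\le G(0,1)$.

The data $(0,1)$ are the maximum of the data $(0,-1)$ and $(2,1)$, whose configurations are ordered. By Lemma 2, w.o.p.,
$$G(0,1)\le G(0,-1)\vee G(2,1)+1.$$
By (3), up to factors $e^{O(1+R/N)}$,
$$Ee^{G(2,1)}=e^{-3R},\qquad Ee^{-G(0,1)}=e^{R},\qquad Ee^{G(0,-1)}=e^R.$$
Markov's inequality and Cauchy–Schwarz give $P(G(2,1)\ge G(0,1)-1)\le Ce^{-R/2}$. Off this event, w.o.p.,
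$$G(0,1)-1\le G(0,0)\le G(0,-1)+1.$$
Hence $P(|G(0,0)|>3R+1)\le Ce^{-R/2}+O(N^{-\infty})$. Finally, $P(|h_0(R)-h_0(0)|>3R)\le Ce^{-R}$. ∎

**Lemma 5.** *Let $N^{-5/2}\le t\le T$ and $t^{2/3}\le R\le tN^{0.9}$, and put $\lambda=R/t$. Outside an event of probability $C\exp(-cR^2t^{-4/3})+O(N^{-\infty})$, the following hold for all $|y|\le2R$.*

1. *$\Gamma_t(x,y)\le\lambda(8R-|x|)$ for all $x$.*
2. *$\max_{|x|\le R}\Gamma_t(x,y)\ge-C\lambda R$.*
3. *If $|h(x)-h(0)|\le\lambda(|x|+R)/2$ for all $x$, then every maximizer of $h(x)+\Gamma_t(x,y)$ satisfies $|x|\le C_0R$.*

*Proof.* For $\beta\in\frac\lambda{10}\mathbb Z$ with $|\beta|\le3\lambda$, let $B^\beta$ be the stationary solution of tilt $\beta$, with $B^\beta_0(0)=0$. The mean of $B^\beta_t(y)$ is $2\beta y+\beta^2t$, with relative error $O(\lambda/N)$ in each term.

Put $\epsilon=10^{-3}$. Outside an event of the stated probability, for all $x,y,\beta$,
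$$|B^\beta_0(x)-2\beta x|\le\epsilon\lambda(|x|+R),\qquad|B^\beta_t(y)-2\beta y-\beta^2t|\le\epsilon\lambda(|y|+R).$$
Indeed, the spatial increments at both times are random walks. The exponential maximal inequality controls them with failure probability $Ce^{-c\lambda^2R}$, and $\lambda^2R\ge R^2t^{-4/3}$. To control $B^\beta_t(0)$, apply Lemma 4 at the tilted parameter, with $N$ replaced by a number of order $Nt^{1/3}$. It shows that $B^\beta_t(0)-B^\beta_0(x_\beta)$ has exponential tails on scale $t^{1/3}$ about its mean, where $x_\beta=O(R)$ is the foot of the characteristic.

Since $\varepsilon_N\le\epsilon\lambda R$, Lemma 3 gives
$$\Gamma_t(x,y)\le2\beta(y-x)+\beta^2t+\epsilon\lambda(|x|+5R)\qquad\text{for all }x,\beta.\tag{6}$$
It also gives, for each $\beta$, a point $x_*$ with
$$\Gamma_t(x_*,y)\ge2\beta(y-x_*)+\beta^2t-\epsilon\lambda(|x_*|+5R).\tag{7}$$

Taking $\beta=\pm\lambda$ in (6) proves item 1. For item 2, choose $\beta$ with $|y+\beta t|\le R/20$. Comparing (7) with (6) at $\beta\pm\lambda/10$ yields
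$$|x_*-y-\beta t|\le R/20+10\epsilon(|x_*|+5R).$$
Hence $|x_*|\le R$, and (7) proves item 2. Item 3 follows from items 1 and 2. ∎

## 4. Comparing two models over a short time

Let $\delta$ be small, and put
$$r=\delta^{0.55},\qquad \ell=\log(1/\delta),\qquad L=1/\delta,\qquad J=[-2L,2L].$$
Call a quantity *tiny* if it is $O(\exp(-\delta^{-c}))$ for some $c>0$, and *negligible* if it is $O(\delta^n)$ for every $n$.

In stationarity, $(h^N_0,h^N_\delta)$ is tight by Donsker's theorem and Lemma 4. Let $\pi$ be a subsequential limit of its law on $J$, modulo a common constant. Write $(h,k)$ for a sample from $\pi$. All bounds below are uniform in the choice of $\pi$.

### 4.1 Properties of the limit

**Lemma 6.** *The law $\pi$ has the following properties.*

*(i) Both $h$ and $k$ are Brownian motions of variance 2, and $\sup_J|k-h|\le\sqrt r$ except with tiny probability.*

*(ii) Let $a,z\in J$ with $z-a\ge r/3$. The conditional law of $(k-h)|_{\le a}$ given $h$ is within tiny mean total variation distance of a kernel that depends only on the increments of $h$ to the left of $z$. The same holds with left and right exchanged, and with $h$ and $k$ exchanged.*

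*(iii) Let $r/3\le z-a\le r$, and let $\lambda$ be real with $|\lambda|\le2\ell/\sqrt r$. Let $F$ be a function of $(h,k)|_{\le a}$ with $|F|\le1$ that vanishes unless $|k(a)-h(a)|<2\sqrt r$. Then*
$$E\big[Fe^{\lambda(h(z)-k(a))}\big]=e^{-\delta\lambda^3/3}\,E\big[Fe^{\lambda(k(z)-k(a))}\big]+\text{tiny}.\tag{8}$$
*Similarly, let $r/3\le b-z\le r$, and let $F$ be a function of $(h,k)|_{\ge b}$ with $|F|\le1$ that vanishes unless $|k(b)-h(b)|<2\sqrt r$. Then*
$$E\big[Fe^{\lambda(k(b)-h(z))}\big]=e^{+\delta\lambda^3/3}\,E\big[Fe^{\lambda(k(b)-k(z))}\big]+\text{tiny}.\tag{9}$$

*Proof.* (i) Apply Lemma 4 on a grid of spacing $\delta$, noting that $\sqrt r/\delta^{1/3}$ is a negative power of $\delta$. Between grid points use the Brownian modulus of continuity.

(ii) For finite $N$, let $\tilde h_0$ equal $h_0$ to the left of $z$. To the right of $z$, give it independent increments with a tilt of size at most $2\ell/\sqrt r$. Use the same noise for both profiles.

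Apply Lemma 5 with $t=\delta$ and $R=\delta^{0.6}$, centered at each point of $J\cap R\mathbb Z$. The slope $R/\delta=\delta^{-0.4}$ is much larger than the tilt. So both profiles satisfy the hypothesis of item 3 at every center, except with tiny probability. Since $R\ll r$, Lemma 3 gives
$$\sup_{J\cap(-\infty,a]}|\Phi_\delta h_0-\Phi_\delta\tilde h_0|\le2\varepsilon_N,\tag{10}$$
except with a probability whose limsup in $N$ is tiny.

Take the tilt to be zero and pass to a joint limit. We obtain $\tilde k$, which equals $k$ to the left of $a$ except with tiny probability, and whose conditional law given $h$ involves only $h|_{\le z}$. This proves the first claim. The right-hand version has the same proof. The versions with $h$ and $k$ exchanged follow because $(h,k)$ and $(k^*,h^*)$ have the same law.

(iii) It suffices to take $F$ Lipschitz, since the error bound will not involve its Lipschitz constant. Apply (3), and then change measure on $(a,z]$ in the final profile:
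$$
\begin{aligned}
E^{0,\lambda}_z\big[Fe^{\lambda(h_0(z)-h_\delta(a))}\big]&=e^{-\delta\lambda^3/3+(z-a)\lambda^2+o(1)}\,\bar E^{0,\lambda}_a[F]\\
&=e^{-\delta\lambda^3/3+o(1)}\,\bar E^{0,\lambda}_z\big[Fe^{\lambda(h_\delta(z)-h_\delta(a))}\big].
\end{aligned}
$$
Both integrands have $L^2$ norm at most $e^{C\ell^2}$. By (10), its time reversal, and Cauchy–Schwarz, we may replace both $P^{0,\lambda}_z$ and $\bar P^{0,\lambda}_z$ by the stationary law at a tiny cost. Letting $N\to\infty$ gives (8). For (9), use the tilts $(\lambda,0)$ instead. ∎

### 4.2 Joining two models side by side

Let $\pi$ and $\pi'$ come from two models in (Z) or (C), each at its own density and with its own scaling (2). We couple them in two ways.

- *Forward,* with expectation $E$: $(h,k)\sim\pi$ and $(h,k')\sim\pi'$, conditionally independent given $h$.
- *Backward,* with expectation $\bar E$: $(h,k)\sim\pi$ and $(h',k)\sim\pi'$, conditionally independent given $k$.

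For a window $W=[a,b]$, let $[u,u']_W$ be the continuous function that equals $u$ to the left of $W$, equals $u'$ to the right of $W$, and is linear on $W$. Define
$$(h^W,k^W)=\begin{cases}([h,h]_W,\ [k,k']_W)&\text{in the forward coupling},\\ ([h,h']_W,\ [k,k]_W)&\text{in the backward coupling}.\end{cases}$$

**Lemma 7.** *If $W\subset J$ and $r\le|W|\le2r$, the forward and backward laws of $(h^W,k^W)$ are at negligible total variation distance.*

*Proof.* The pair is determined by three objects: its restriction $X$ to the left of $a$ modulo a constant, its restriction $X'$ to the right of $b$ modulo a constant, and $\Delta=k^W(b)-k^W(a)$. Let $z_1<z_2$ trisect $W$. Write $\Delta=\xi+Z+\xi'$, where

| | $\xi$ | $Z$ | $\xi'$ |
|---|---|---|---|
| forward | $h(z_1)-k(a)$ | $h(z_2)-h(z_1)$ | $k'(b)-h(z_2)$ |
| backward | $k(z_1)-k(a)$ | $k(z_2)-k(z_1)$ | $k(b)-k(z_2)$ |

By Lemma 6(ii), at a tiny cost we may assume in each coupling that $(X,\xi)$, $Z$ and $(X',\xi')$ are independent. By Lemma 6(i), we may also restrict to the event that the two profiles differ by less than $2\sqrt r$ at $a$ and at $b$.

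With this restriction, define complex measures
$$\mu_\lambda=E[e^{\lambda\xi};X\in\cdot],\qquad\mu'_\lambda=E[e^{\lambda\xi'};X'\in\cdot],$$
and define $\bar\mu_\lambda,\bar\mu'_\lambda$ likewise for the backward coupling. The Fourier transforms in $\Delta$ of the two laws are
$$e^{-|W|\tau^2/3}\,\mu_{\mathrm i\tau}\otimes\mu'_{\mathrm i\tau}\qquad\text{and}\qquad e^{-|W|\tau^2/3}\,\bar\mu_{\mathrm i\tau}\otimes\bar\mu'_{\mathrm i\tau}.\tag{11}$$

For $|F|\le1$, consider the entire function
$$\lambda\mapsto\mu_\lambda(F)-e^{-\delta\lambda^3/3}\bar\mu_\lambda(F).$$
On the disc $|\lambda|\le2\ell/\sqrt r$ it is bounded by $e^{C\ell^2}$, since $\delta|\lambda|^3\le1$ there. By (8), it is tiny on the real diameter. Seen from $\mathrm i\tau$ with $|\tau|\le\ell/\sqrt r$, that diameter has harmonic measure bounded below in the relevant half-disc. The two-constants theorem therefore shows that the function is tiny at $\mathrm i\tau$, uniformly in $F$.

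The same argument applies to (9). Thus, for $\lambda=\mathrm i\tau$ in this range and up to tiny errors in total variation,
$$\mu_\lambda=e^{-\delta\lambda^3/3}\bar\mu_\lambda,\qquad\mu'_\lambda=e^{+\delta\lambda^3/3}\bar\mu'_\lambda.$$
The two phases cancel in (11). This is where the normalization (2) of both models is used.

The range $|\tau|>\ell/\sqrt r$ contributes negligibly because of the Gaussian factor. By Fourier inversion, the difference of the two laws has a measure-valued density in $\Delta$ whose norm is uniformly negligible. Integrate over $|\Delta|\le1$. The event $|\Delta|>1$ has tiny probability under both laws. ∎

### 4.3 The exchange estimate

Fix $\vartheta\in\mathbb R$ and $\gamma\in(0,1]$. Let $\underline g$ and $\overline g$ be real functions on nonempty finite sets $\underline S,\overline S\subset[-L,L]$. Put
$$\underline M(h)=\min_{x\in\underline S}\big(h(x)-\underline g(x)\big),\qquad\overline M_u(h)=\max_{x\in\overline S}\big(h(x+u)+\overline g(x)\big),$$
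$$V(h)=e^{-\mathrm i\vartheta\underline M(h)},\qquad U(h)=\frac1\gamma\int_0^\gamma e^{\mathrm i\vartheta\overline M_u(h)}\,du.\tag{12}$$
The product $V(h)U(k)$ is unchanged when a common constant is added to $h$ and $k$.

**Proposition 8.** *Uniformly in $\underline S,\overline S,\underline g,\overline g$,*
$$\big|E_\pi[V(h)U(k)]-E_{\pi'}[V(h)U(k)]\big|\le C_{\vartheta,\gamma}\,\delta^{1.05}.$$

*Proof.* **Step 1: telescoping in space.** Define
$$Q(W)=E[V(h)U(k^W)]+\bar E[V(h^W)U(k)]-E[V(h^W)U(k^W)].$$
Take consecutive windows of length $r$ across $J$. There are $n\le4L/r$ of them. For the leftmost window, $Q$ equals $E_{\pi'}[VU]$. For the rightmost, it equals $E_\pi[VU]$. It therefore suffices to bound the sum of $|Q(W)-Q(\widetilde W)|$, where $\widetilde W$ is a union of two adjacent windows and $W$ is one of the two.

Write $V=V(h)$, $V_1=V(h^W)$ and $V_0=V(h^{\widetilde W})$. Define $U,U_1,U_0$ in the same way from $k$. Then
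$$Q(W)-Q(\widetilde W)=E[(V-V_1)(U_1-U_0)]+\bar E[(V_1-V_0)(U-U_0)]+(\bar E-E)[(V_1-V_0)U_0].\tag{13}$$
The last integrand is a bounded function of $(h^W,k^W)$, so the last term is negligible by Lemma 7.

**Step 2: negative correlation.** Let $B$ be $h$ in the forward coupling and $k$ in the backward coupling. Put $\sigma=\ell\sqrt r$, and let $x_0$ be the center of $\widetilde W$. Except with negligible probability, $B$ oscillates by at most $\sigma$ on $\widetilde W$, and every profile in (13) is within $\sigma$ of $B$.

Suppose that two such profiles agree off $\widetilde W$ but have different values of $\underline M$. Then one of them attains the minimum in $\widetilde W$, so the event
$$D=\Big\{B(x_0)-\max_{\underline S\cap\widetilde W}\underline g\le\underline M(B)+3\sigma\Big\}$$
occurs, with the convention $\max\emptyset=-\infty$. Similarly, a change in $\overline M_u$ forces
$$D'_u=\Big\{B(x_0)+\max_{\overline S\cap(\widetilde W-u)}\overline g\ge\overline M_u(B)-3\sigma\Big\}.$$
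Each change is at most $2\sigma$.

The event $D$ is increasing in the values $B(x)-B(x_0)$, and $D'_u$ is decreasing in them. These values are increasing functions of the independent increments of $B$ away from $x_0$. Harris's inequality gives $P(D\cap D'_u)\le P(D)P(D'_u)$. Taking $u$ uniform on $[0,\gamma]$ and independent of $B$, we obtain
$$|Q(W)-Q(\widetilde W)|\le C\sigma^2P(D)P(D'_u)+\text{negligible}.\tag{14}$$

**Step 3: from near-optimizers to optimizers.** Let $W^+$ be the $\sigma^2$-neighborhood of $\widetilde W$. Let $\psi$ equal $5\sigma$ on $\widetilde W$, vanish off $W^+$, and be linear in between. Then $\int(\psi')^2=50$.

On $D$ and the oscillation event, the minimum defining $\underline M(B-\psi)$ is attained in $W^+$. Let $\underline Y$ be the almost surely unique minimizer for $\underline M(B)$. The Cameron–Martin formula and Hölder's inequality give
$$P(D)\le C\,P(\underline Y\in W^+)^{0.99}+\text{negligible}.$$
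Each point lies in $O(\ell^2)$ of the sets $W^+$. Hence
$$\sum_{\widetilde W}P(D)\le Cn^{0.01}\ell^2.$$

Using $B+\psi$ gives the same bound for $P(D'_u)$, with $\underline Y$ replaced by
$$\overline Y=u+\operatorname*{argmax}_{x\in\overline S}\big(B(x+u)+\overline g(x)\big).$$
Brownian increments are stationary, so this argmax is independent of $u$. Thus $\overline Y$ has density at most $1/\gamma$, and $P(D'_u)\le C\sigma^{1.98}$.

Summing (14) gives at most $C\sigma^{3.98}n^{0.01}\ell^2\le C\delta^{1.079}\ell^6$. ∎

## 5. The stationary limit

**Proposition 9.** *In stationarity with $h^N_0(0)=0$, the pair $(h^N_0,h^N_T)$ converges in law, locally uniformly, to $(B,\mathfrak h_T)$. Here $B$ is two-sided Brownian motion of variance 2, and $\mathfrak h_0=B$.*

*Proof.* Take two models, and use primes for the second. Pass to a subsequence along which $(h_0,h_T)$ converges for both. We show that the two limits agree.

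Let $V_0,U_0$ be as in (12), with fixed sets and functions. Let $\delta=T/n$, and pass to a further subsequence that defines $\pi$ and $\pi'$. Write $\Phi^*_th=(\Phi_th^*)^*$ for the reversed evolution, and set
$$V^N_j(h)=E\,V_0(\Phi^*_{j\delta}h),\qquad U^N_j(h)=E\,U_0(\Phi'_{j\delta}h).$$
Write $\approx$ for equality up to an error whose limsup in $N$ is tiny in $\delta$.

Let $h$ be a stationary profile, let $\delta\le t\le T$, and let $y$ be one of our fixed points. Apply Lemmas 3 and 5 with $R=L/C_0$. Except with probability $\approx0$,
$$\Phi^*_th(y)=\min_{|x|\le L}\big(h(-x)-\Gamma_t(x,-y)\big)+o(1),\qquad\Phi'_th(y)=\max_{|x|\le L}\big(h(x)+\Gamma'_t(x,y)\big)+o(1).$$
Here $\Gamma$ and $\Gamma'$ are independent of $h$. Substitute these formulas into $V^N_j$ and $U^N_j$, applying the second one to $h(\cdot+u)$ by translation invariance.

This gives functionals $V_j,U_j$ on $C(J)$, still depending on $N$, that are averages of functionals of the form (12). They are bounded by 1 and $|\vartheta|$-Lipschitz, and
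$$E|V^N_j(h_0)-V_j(h_0)|\approx0,\qquad E'|U^N_j(h_0)-U_j(h_0)|\approx0.$$

Put $\Psi_j=E[V_j(B)U_{n-j}(B)]$. Weak convergence is uniform over uniformly bounded, uniformly Lipschitz functionals. So time reversal in the first model gives
$$\Psi_{j+1}\approx E[V^N_{j+1}(h_0)U_{n-j-1}(h_0)]=E[V^N_j(h_0)U_{n-j-1}(h_\delta)]\approx E_\pi[V_j(h)U_{n-j-1}(k)].$$
The Markov property of the second model gives
$$\Psi_j\approx E'[V_j(h_0)U^N_{n-j}(h_0)]=E'[V_j(h_0)U^N_{n-j-1}(h_\delta)]\approx E_{\pi'}[V_j(h)U_{n-j-1}(k)].$$
In the same way, $\Psi_n\approx E[V_0(h_0)U_0(h_T)]$ and $\Psi_0\approx E'[V_0(h_0)U_0(h_T)]$. By Proposition 8,
$$\lim_N\big|E[V_0(h_0)U_0(h_T)]-E'[V_0(h_0)U_0(h_T)]\big|\le Cn\delta^{1.05}=CT\delta^{0.05}.$$

Let $\delta\to0$, and then $\gamma\to0$. Since $\vartheta$ is arbitrary, $\underline M(h_0)-\overline M_0(h_T)$ has the same law under both limits. The following quantity, which is finite by Lemma 4, therefore also agrees:
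$$E\big(\underline M(h_0)-\overline M_0(h_T)\big)^+=\int_{\mathbb R}P\big(h_0+c\ge\underline g\text{ on }\underline S,\ \ h_T+c\le-\overline g\text{ on }\overline S\big)\,dc.$$
As $\underline g$ and $\overline g$ vary, these are the masses of all orthants under the $\sigma$-finite law of $(h_0|_{\underline S}+c,\,h_T|_{\overline S}+c)$, where $c$ has Lebesgue measure. They determine that law, and hence the finite-dimensional laws of $(h_0,h_T)$ modulo a constant. So the two limits agree.

Finally, take the second model to be $g(n)=\mathbf 1_{n\ge1}$ at density $\rho=1$. Then $\chi=2$, $H=\frac12$, $H'=\frac14$ and $H''=-\frac14$. The numbers $\mathsf h_s(i)-i$ are the particle positions of TASEP at density $\frac12$.

With $\epsilon^{-1}=2N^2$, a point $(x,a)$ on the graph of (2) corresponds to the point $(-x+O((1+|a|)/N),\,a+O(1/N))$ on the graph in (F1). Conditioning on the initial data and using (F1) and reflection invariance identifies the limit. ∎

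## 6. Proof of the Theorem

### 6.1 Continuous initial data

Let $\mathcal C_K$ be the set of continuous $h$ with $|h(x)|\le K(1+|x|)$, with the topology of locally uniform convergence. Fix $t>0$. For $L\le\infty$, now a free parameter, put
$$\Phi^Lh(y)=\max_{|x|\le L}\big(h(x)+\Gamma_t(x,y)\big).$$
By Lemma 5, for each compact set $Y$,
$$\lim_{L\to\infty}\limsup_N P\big(\Phi^Lh\ne\Phi^\infty h\text{ on }Y\text{ for some }h\in\mathcal C_K\big)=0.\tag{15}$$

**Finite-dimensional laws.** Let $F$ be a bounded Lipschitz function of finitely many heights, and put $a_N(h)=EF(\Phi^\infty h)$. The map $\Phi^L$ is 1-Lipschitz in $h|_{[-L,L]}$. By (15) and a diagonal argument, every subsequence has a further subsequence along which $a_N(h_N)\to a(h)$ whenever $h_N\to h$ in some $\mathcal C_K$. The limit $a$ is continuous on each $\mathcal C_K$.

Let $B$ be Brownian motion plus an independent Gaussian constant. Proposition 9 and Lemma 3 give $a(B)=E[F(\mathfrak h_t)\mid\mathfrak h_0=B]$ almost surely. For $h\in\mathcal C_K$, every neighborhood of $h$ in $\mathcal C_{K+1}$ contains $B$ with positive probability. By continuity and (F2),
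$$a(h)=E[F(\mathfrak h_t)\mid\mathfrak h_0=h]\qquad\text{for every }h\in\mathcal C_K.$$

Now let deterministic initial profiles $h^N_0$ converge to $h$ in $\mathcal C_K$. For large $N$, they lie between the discretizations of two Lipschitz functions in $\mathcal C_{K+1}$, which can be chosen arbitrarily close to $h$ on $[-L,L]$. Monotonicity, Lemma 3 and (15) show that $h^N_t-\Phi^\infty h\to0$ locally uniformly in probability. This proves convergence of the finite-dimensional laws.

**Tightness.** It suffices to treat $\Phi^Lh$ on a compact interval $Y$. The initial configuration of $\Gamma_t(x,\cdot)$ increases with $x$, so its increments at time $t$ do too. Hence the increments of $\Phi^Lh$ lie between those of $\Gamma_t(-L,\cdot)$ and $\Gamma_t(L,\cdot)$.

For a large fixed $\beta$, Lemma 4 shows that the stationary solution $B^\beta_t$ equals $\beta^2t+O_P(\beta)$ on $Y$. By Lemma 5, the points $x\le L$ contribute at most $O_P(\beta)$ to its variational formula. So with high probability all its maximizers exceed $L$. In that case, the increments of $\Gamma_t(L,\cdot)$ on $Y$ are at most those of $B^\beta_t$ plus $2\varepsilon_N$. The solution $B^{-\beta}_t$ gives the matching lower bound. Both are random walks with bounded drift, which proves tightness.

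**Several times.** Up to tight additive constants, $h^N_0$ lies between the product data with tilts $(K,-K)$ and $(-K,K)$. The configurations of these two solutions stay between those of $B^{-K}$ and $B^K$, and their heights at $0$ are tight. Hence $\sup_x|h^N_t(x)|/(1+|x|)$ is tight.

The hypotheses of (a) thus hold again at time $t$. The Skorokhod representation extends the conclusion to random initial data, and the Markov property gives several times. This proves (a).

### 6.2 Step initial data

Here $h^N_t=\Gamma_t(0,\cdot)$. Let $u_K(x)=-K|x|$. The initial profile is at most $u_K+o_P(1)$, so
$$\Gamma_t(0,\cdot)\le\Phi_tu_K+o_P(1).\tag{16}$$
By (F2), the fixed point started from $u_K$ decreases to the narrow wedge solution as $K\to\infty$. Together with (a), this gives the upper bound in stochastic order.

For the lower bound, we first show that
$$\lim_{\delta\to0}\liminf_NP\Big(\min_{|x|\le\delta^{0.6}}\Gamma_\delta(0,x)\ge-C\delta^{0.2}\Big)=1.\tag{17}$$
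Let $t_j=2^{-j}\delta$ and $R_j=t_j^{0.6}$. Choose $j_0$ so that $t_{j_0}$ has order $N^{-2.1}$.

At time $t_{j_0}$ and for $|x|\le R_{j_0}$, the microscopic times and positions are $O(N^{0.9})$. The microscopic height is nonincreasing in space and agrees with that of $\omega$ on the negative half-line. It is therefore $O_P(N^{0.9})$, and so $\Gamma_{t_{j_0}}(0,x)\ge-o_P(1)$ on this window.

Since $R_{j-1}\le2R_j$, we can apply item 2 of Lemma 5 on the time interval $[t_j,t_{j-1}]$. With (5), it gives
$$\min_{|y|\le R_{j-1}}\Gamma_{t_{j-1}}(0,y)\ge\min_{|x|\le R_j}\Gamma_{t_j}(0,x)-Ct_j^{0.2},$$
except with probability $C\exp(-ct_j^{-2/15})+O(N^{-\infty})$. Summing over $j$ proves (17).

On the event in (17), inequality (5) yields
$$\Gamma_t(0,y)\ge\max_{|x|\le\delta^{0.6}}\Gamma_{\delta,t}(x,y)-C\delta^{0.2}.$$
On the other hand, Lemma 3 shows that the solution started from $u_K$ at time $\delta$ is at most
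$$\max\Big\{\max_{|x|\le\delta^{0.6}}\Gamma_{\delta,t}(x,y),\ \ \max_x\Gamma_{\delta,t}(x,y)-K\delta^{0.6}\Big\}+o(1).$$
By (a), the limit of that solution dominates the narrow wedge solution at time $t-\delta$, for every $K$. By Lemma 5, $\max_x\Gamma_{\delta,t}(x,y)$ is tight. So the second entry becomes irrelevant as $K\to\infty$. Letting $\delta\to0$ gives the lower bound, jointly at finitely many points $y$. Tightness in $y$ follows from the increment bounds of §6.1.

For several times, note that $h=\Gamma_{t_1}(0,\cdot)$ is regular with respect to $\omega$ at time $t_1$. It converges locally uniformly, and by (16) it has a tight linear upper bound. Replace $h$ by $h\vee(-K(1+|x|))$. By Lemmas 3 and 5, this changes the later profiles on compact sets by $o(1)$, with probability tending to one as $K\to\infty$. The same holds for the fixed point by (F2). Part (a) applies to the modified profile, which proves (b).

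### 6.3 The directed landscape

By (b), $\Gamma$ is tight at rational arguments. Every subsequential limit has the marginals required in (F3), and it satisfies the triangle inequality by (5).

The two sides of (16) are ordered and have the same limit law as $N\to\infty$ and then $K\to\infty$. Their difference therefore tends to zero in probability. By translation, each $\Gamma_{t,t'}(x,y)$ is thus approximated by a function of the noise in $(t,t']$ alone. So every subsequential limit has independent time increments, and (F3) proves (c). ∎
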